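\documentclass[a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title{The isospectral torus of a Cantor set\\ and almost everywhere Jacobi inversion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
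The reflectionless Jacobi matrices whose spectrum is a given finite union of intervals form a torus, on which the shift acts as a translation. The general extensions of this picture to infinitely many gaps require Widom's condition, which excludes all sets of measure zero. We construct the isospectral torus of every uniformly perfect compact set $E\subset\R$, and in particular of the middle third Cantor set. We prove that the entries of the finite gap approximations converge in $L^2$ as functions of the angles, and that the Abel map becomes an isomorphism of measure spaces in the limit. Almost every point of the torus gives a Besicovitch almost periodic Jacobi matrix with spectrum $E$, whose density of states is the equilibrium measure. For the Cantor set these matrices have purely singular continuous spectrum, and the parametrization cannot be made continuous. The main step is a Sobolev estimate on the finite gap torus that is uniform in the genus. We obtain it by evaluating space averages through the Abel map.
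\end{abstract}

\section{Introduction}
Let $E\subset\R$ be a compact set without isolated points, with convex hull $[e_-,e_+]$ and infinitely many gaps $U_j=(l_j,r_j)$, $j\ge1$, and consider Jacobi matrices
\[
(J\psi)_n=a_{n-1}\psi_{n-1}+b_n\psi_n+a_n\psi_{n+1},\qquad a_n>0,\quad b_n\in\R,\quad n\in\Z,
\]
with spectrum in $E$. Let $J_+$ and $J_-$ be the restrictions of $J$ to $n\ge1$ and $n\le-1$. We write $\nu$ for the spectral measure of $(J,\delta_0)$, $\tau_+$ for $a_0^2$ times that of $(J_+,\delta_1)$, and $\tau_-$ for $a_{-1}^2$ times that of $(J_-,\delta_{-1})$. Then
\begin{equation}\label{G}
G(z):=\int\frac{d\nu(t)}{t-z}\qquad\text{satisfies}\qquad -\frac1{G(z)}=z-b_0+\int\frac{d\tau_+(t)+d\tau_-(t)}{t-z}.
\end{equation}
Since $G$ increases on $U_j$, there is a unique $\mu_j\in[l_j,r_j]$ such that $G<0$ on $(l_j,\mu_j)$ and $G>0$ on $(\mu_j,r_j)$. If $\mu_j\in U_j$, then $\mu_j$ is an atom of exactly one of $\tau_\pm$, because otherwise it would be an eigenvalue of $J$. We set $\eps_j=\pm1$ accordingly. The pair $(\mu_j,\eps_j)$ is a point of the circle $\T_j$ made of two copies of $[l_j,r_j]$ glued at the endpoints. The sequence $D=(\mu_j,\eps_j)_{j\ge1}\in\cD:=\prod_j\T_j$ is the \emph{divisor} of $J$.

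Assume that $E$ is regular for the Dirichlet problem. Let $g(z,x)$ be the Green function of $\hat\C\setminus E$, let $g=g(\cdot,\infty)$, let $\rho$ be the equilibrium measure, and let $\omega_k(z)$ be the harmonic measure of $E\cap[r_k,e_+]$ at $z$. Put
\[
h_j=\max_{U_j}g,\qquad \Omega_k=\rho([e_-,l_k]),\qquad \tilde\omega_k(x)=\omega_k(x)-\omega_k(l_j)\quad\text{for }x\in[l_j,r_j].
\]
With $\T=\R/\Z$, the Abel map $\cA=(\cA_k)_{k\ge1}:\cD\to\T^\infty$ and the function $S$ are given formally by
\begin{equation}\label{series}
\cA_k(D)=\frac12\sum_j\eps_j\,\tilde\omega_k(\mu_j)\mod 1,\qquad S(D)=\sum_j\eps_j\,g(\mu_j).
\end{equation}

\paragraph{Known results for finite gap sets.}
Let $E_N=[e_-,e_+]\setminus(U_1\cup\dots\cup U_N)$. The objects attached to $E_N$ carry an index $N$. Let
\[
R(z)=(z-e_-)(z-e_+)\prod_{j=1}^N(z-l_j)(z-r_j),\qquad \sqrt{R(z)}\sim z^{N+1}\quad\text{as }z\to\infty.
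\]
The following facts are classical; see \cite[Chapters 8 and 9]{Teschl} and \cite{SY,CSZ1}.
\begin{itemize}
\item[(F1)] Each $D\in\T_1\times\dots\times\T_N$ is the divisor of exactly one reflectionless Jacobi matrix with spectrum $E_N$. Its entries depend continuously on $D$, and $G(z)=-\prod_{j=1}^N(z-\mu_j)/\sqrt{R(z)}$.
\item[(F2)] If $\T_j$ is identified with the real oval of the curve $w^2=R(z)$ over $[l_j,r_j]$, then $\cA^N$ is a diffeomorphism of $\T_1\times\dots\times\T_N$ onto $\T^N$.
\item[(F3)] The shift $(a_n,b_n)\mapsto(a_{n+1},b_{n+1})$ adds $\Omega^N=(\Omega^N_1,\dots,\Omega^N_N)$ to $\cA^N(D)$.
\end{itemize}
Let $D^N(\alpha)$ be the divisor with Abel image $\alpha$, and let $J^N(\alpha)$ be the corresponding matrix. Its entries are
\[
a_n=a^N(\alpha+n\Omega^N),\qquad b_n=b^N(\alpha+n\Omega^N)
\]
for two functions $a^N,b^N$ on $\T^N$. We regard $D^N,J^N,a^N,b^N$ as functions on $\T^\infty$ that depend only on the first $N$ angles, and we equip $\T^\infty$ with its Haar measure.

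\paragraph{Known results for infinitely many gaps.}
Sodin and Yuditskii \cite{SY} extended (F1)--(F3) to homogeneous sets, for which $\cA$ is a homeomorphism. More generally, the series \eqref{series} converge absolutely under Widom's condition $\sum_jh_j<\infty$. In that setting, and under two further hypotheses, Volberg and Yuditskii \cite{VY} showed that the Abel map is one-to-one almost everywhere, although uniform almost periodicity may fail.

Widom's condition forces $E$ to have positive Lebesgue measure \cite{CSZ2}, so none of this applies to the classical Cantor sets. The problem of finding an isospectral torus for them was raised by Kr\"uger and Simon \cite{KS} and by Mantica \cite{Mantica}; see also \cite{Alpan}. Mantica proposed to obtain it from the tori of the sets $E_N$, and computed the Fourier coefficients of the functions $a^N$ numerically. To our knowledge, it has remained open whether these functions converge, and whether the Jacobi inversion problem $\cA(D)=\alpha$ has a meaning for such sets.

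\paragraph{Statement of results.}
The set $E$ is \emph{uniformly perfect} if there is an $\eta>0$ such that, for all $e\in E$ and $0<s<\diam E$, some $t\in E$ satisfies $\eta s\le|t-e|\le s$. Such sets are regular. They include the homogeneous sets and all self-similar Cantor sets generated by finitely many contractions with disjoint images.

Our first theorem solves the Jacobi inversion problem almost everywhere.

\begin{theorem}[Jacobi inversion]\label{thm1}
Let $E$ be uniformly perfect. There is a unique probability measure $\PP$ on $\cD$ under which the $\eps_j$ are independent fair signs, independent of $(\mu_j)_{j\ge1}$, and $(\mu_1,\dots,\mu_K)$ has the density
\begin{equation}\label{density}
\det\big(\omega_k'(\mu_j)\big)_{j,k=1}^K\qquad\text{on }U_1\times\dots\times U_K
\end{equation}
for every $K$. The series \eqref{series} converge $\PP$-almost surely. The map $\cA$ carries $\PP$ to the Haar measure of $\T^\infty$ and is one-to-one on a set of full measure. Its inverse $\alpha\mapsto D(\alpha)$ is the limit in measure of $D^N(\alpha)$.
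\end{theorem}

We abbreviate $S(D(\alpha))$ to $S(\alpha)$ and put $\Omega=(\Omega_k)_{k\ge1}$. A sequence $(x_n)_{n\in\Z}$ is \emph{Besicovitch almost periodic} with frequencies in a group $M\subset\R$ if it is a limit of finite sums $\sum_{\lambda\in M}c_\lambda e^{2\pi i\lambda n}$ in the seminorm $\limsup_{n}\big(\frac1{2n+1}\sum_{|k|\le n}|x_k|^2\big)^{1/2}$.

\begin{theorem}[The isospectral torus]\label{thm2}
Let $E$ be uniformly perfect. As $N\to\infty$, the functions $a^N$ and $b^N$ converge in $L^2(\T^\infty)$ to
\begin{equation}\label{ab}
a(\alpha)=\capa(E)\,e^{\frac12(S(\alpha)-S(\alpha+\Omega))},\qquad
b(\alpha)=\frac{e_-+e_+}2+\sum_{j\ge1}\Big(\frac{l_j+r_j}2-\mu_j(\alpha)\Big).
\end{equation}
Let $J(\alpha)$ have the entries $a_n=a(\alpha+n\Omega)$ and $b_n=b(\alpha+n\Omega)$. For almost every $\alpha$:
\begin{itemize}
\item[(a)] $J(\alpha)$ has spectrum $E$ and divisor $D(\alpha)$. In particular, $J(\alpha)$ determines $\alpha$.
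\item[(b)] The density of states of $J(\alpha)$ is $\rho$, and $(a_1\cdots a_n)^{1/n}\to\capa(E)$.
\item[(c)] The sequences $(a_n)$ and $(b_n)$ are Besicovitch almost periodic, with frequencies in the group generated by $1,\Omega_1,\Omega_2,\dots$
\end{itemize}
\end{theorem}

\begin{remark}
No arithmetic condition is imposed on $\Omega$, and the limit does not depend on the order in which the gaps are opened. Theorem \ref{thm2} implies that every Fourier coefficient of $a^N$ and $b^N$ converges, with no loss of $\ell^2$ mass. By the Thouless formula, (b) says that the Lyapunov exponent is $g$, which vanishes on $E$.
\end{remark}

We call $E$ \emph{porous} if for each $t\in E$ there are a constant $C_t$ and infinitely many $k$ with $\dist(t,U_k)\le C_t|U_k|$. A porous set has no density points, and so has measure zero.

\begin{theorem}[The case of measure zero]\label{thm3}
Let $E$ be uniformly perfect.
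\begin{itemize}
\item[(a)] If $E$ is porous, then $J(\alpha)$ has purely singular continuous spectrum for almost every $\alpha$.
\item[(b)] If $|E|=0$, then the pair $(a,b)$ does not agree almost everywhere with a continuous function on $\T^\infty$.
\end{itemize}
\end{theorem}

Part (b) shows that the measurable parametrization in Theorem \ref{thm2} cannot be upgraded to a continuous one. The middle third Cantor set is uniformly perfect and porous, so we obtain the following.

\begin{corollary}[The middle third Cantor set]
The finite gap tori of the middle third Cantor set converge in $L^2(\T^\infty)$. Almost every point of the limit is a Besicovitch almost periodic Jacobi matrix whose spectrum is the Cantor set and is purely singular continuous.
\end{corollary}

\begin{remark}
Our results concern almost every $\alpha$. They do not decide the separate conjecture of \cite{KS,Mantica} on the recurrence coefficients of the Cantor measure, which is a statement about one particular matrix.
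\end{remark}

\paragraph{Related work.}
Our method starts from an idea of Blackstone, Charlier and Lenells \cite{BCL}. To evaluate a term in the large gap asymptotics of the Bessel process, they use Birkhoff's theorem to pass from a linear flow to the whole torus, and the Abel map to pass from the torus to a product of real ovals. There the average of $\prod_j(z-\mu_j)$ becomes a determinant, which they identify with the polynomial whose zeros are the critical points of their $\mathfrak g$-function. The same change of variables appears in multiphase Whitham averaging \cite{FFM}, and determinant formulas for the Toda chain are found in \cite{Smirnov}.

We apply this change of variables to second moments and conditional laws. The values of $G$ at the critical points of the Green function turn out to be orthogonal. Together with a sum rule, this bounds the gradient of $S^N$ in $L^2$ independently of the genus (Proposition \ref{sobolev}), which is the main new estimate of the paper. The passage from that bound to compactness adapts the hypercontractive argument used for influences of Boolean functions \cite{Talagrand,BKS}.

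Almost periodic Jacobi matrices with a prescribed spectrum of measure zero are known for certain real Julia sets \cite{BBM,PVY}. Those constructions rely on an exact polynomial renormalization, which self-similar sets do not provide. Weaker forms of almost periodicity in the Widom setting have recently been studied in \cite{DLS}.

\paragraph{Overview of the paper.}
In Section \ref{sec2} we compute the space averages that we need on a finite gap torus. The Sobolev estimate is proved in Section \ref{sec3} and converted into compactness in Section \ref{sec4}. Section \ref{sec5} contains the proofs of Theorems \ref{thm1}--\ref{thm3}. The geometric consequences of uniform perfectness are collected in Appendix \ref{app}. Throughout, $C$ and $c$ denote positive constants that depend only on $E$, and $m_k$ is the midpoint of $U_k$.

\section{Space averages on a finite gap torus}\label{sec2}
In this section and the next, $N$ is fixed and we omit it from $g,\rho,\omega_k,\cA$ and $S$. We write $\av{\cdot}$ for the average over $\alpha\in\T^N$, and $\Pi(z)=\prod_{j=1}^N(z-\mu_j)$.

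On the gaps we have \cite{Widom}
\begin{equation}\label{diffs}
g'=\frac{q}{\sqrt R},\qquad \omega_k'=\frac{q_k}{\sqrt R},\qquad \int_{U_j}g'\,dx=0,\qquad\int_{U_j}\omega_k'\,dx=\delta_{jk},
\end{equation}
where $\deg q_k\le N-1$ and $q(z)=\prod_{j=1}^N(z-c_j)$ with $c_j\in U_j$. Define
\[
\bar G(z)=\int\frac{d\rho(t)}{t-z}=-\frac{q(z)}{\sqrt{R(z)}},
\]
so that $\bar G=-g'$ on the gaps. By \eqref{diffs}, the $q_k$ form a basis of the polynomials of degree at most $N-1$. Hence the space
\[
V_d=\Big\{p:\ \deg p\le N+d-1,\quad \int_{U_j}\frac{p}{\sqrt R}\,dx=0\text{ for }j=1,\dots,N\Big\}
\]
has dimension $d$, and $V_1$ is spanned by $q$.

\subsection{The matrix entries}
The following formulas are known \cite{SY}. We include the proof to fix the signs.

\begin{lemma}\label{entries}
We have
\[
a^N(\alpha)^2=\capa(E_N)^2e^{S(\alpha)-S(\alpha+\Omega^N)},\qquad b^N(\alpha)=\frac{e_-+e_+}2+\sum_{j=1}^N(m_j-\mu_j).
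\]
\end{lemma}
\begin{proof}
The second formula follows by expanding $G=-\Pi/\sqrt R$ at infinity. For the first, let $(\mu_j',\eps_j')$ be the divisor of the shifted matrix. By continuity we may assume that $\mu_j,\mu_j'\in U_j$. Let $\psi^\pm$ be the solutions of $J\psi=z\psi$ that decay at $\pm\infty$, and put $\Phi=\psi_1^+\psi_0^-/(\psi_0^+\psi_1^-)$. This function is meromorphic on $\hat\C\setminus E_N$, and it is unimodular on $E_N$ because $J$ is reflectionless. In the gaps, $\psi_0^\pm$ vanishes at the $\mu_j$ with $\eps_j=\pm1$, and $\psi_1^\pm$ at the $\mu_j'$ with $\eps_j'=\pm1$. Moreover $\Phi(z)\sim a_0^2z^{-2}$ at infinity. Thus
\[
\log|\Phi(z)|=\sum_j\eps_jg(z,\mu_j)-\sum_j\eps_j'g(z,\mu_j')-2g(z).
\]
Let $z\to\infty$ and use (F3).
\end{proof}

\subsection{The law of the divisor}
\begin{proposition}\label{law}
If $\alpha$ is uniform on $\T^N$, then the $\eps_j$ are independent fair signs, independent of $(\mu_1,\dots,\mu_N)$, and the latter vector has the density
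\begin{equation}\label{vandermonde}
\det\big(\omega_k'(\mu_j)\big)_{j,k=1}^N=\mathrm{const}\cdot\prod_{i<j}(\mu_j-\mu_i)\prod_j|R(\mu_j)|^{-1/2}\qquad\text{on }U_1\times\dots\times U_N.
\end{equation}
For $I\subset\{1,\dots,N\}$, the density of $(\mu_j)_{j\in I}$ is $\det(\omega_k'(\mu_j))_{j,k\in I}$.
\end{proposition}
\begin{proof}
The identity \eqref{vandermonde} follows from \eqref{diffs}, and it shows that the determinant has constant sign. Integrating over $\mu_j\in U_j$ replaces the $j$-th row by the $j$-th unit vector. Hence the determinant has integral one, is positive, and has the stated marginals. For fixed signs, the Jacobian of $\cA$ has modulus $2^{-N}$ times this determinant. The claim follows from (F2).
\end{proof}

The first identity below is the analogue for our curve of the average computed in \cite{BCL}.

\begin{proposition}\label{moments}
We have $\av{G(z)}=\bar G(z)$, that is, $\av\nu=\rho$. Moreover,
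\begin{equation}\label{orth}
\av{G(c_i)G(c_j)}=0\qquad\text{for }i\ne j.
\end{equation}
\end{proposition}
\begin{proof}
The product $\Pi(z)\prod_{i<j}(\mu_j-\mu_i)$ is the Vandermonde determinant of $\mu_1,\dots,\mu_N,z$, so it is antisymmetric in $z$ and $\mu_k$. If we integrate both variables over $U_k$ with the weight $|R|^{-1/2}$, we get zero. Hence the monic polynomial $\av{\Pi(z)}$ lies in $V_1$ and equals $q(z)$.

The same argument, applied to the Vandermonde determinant of $\mu_1,\dots,\mu_N,z,z'$, shows that $(z-z')\av{\Pi(z)\Pi(z')}$ lies in $V_2$ as a function of each variable. It is antisymmetric. If $q,\hat q$ is a basis of $V_2$, it is therefore a multiple of $q(z)\hat q(z')-\hat q(z)q(z')$, which vanishes at $(c_i,c_j)$.
\end{proof}

\subsection{The gradient of $S$}
The function $\eps g(\mu)$ is smooth on each oval, so $S$ is smooth on $\T^N$. By the symmetry of the signs, $\av S=0$.

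\begin{lemma}\label{gradient}
We have $\partial S/\partial\alpha_k=2y_k$, where $y_k:=\int_{U_k}G(x)\,dx$.
\end{lemma}
\begin{proof}
The function $g'+G=(q-\Pi)/\sqrt R$ has a numerator of degree at most $N-1$. Comparing integrals over the gaps gives $g'+G=\sum_ky_k\omega_k'$. If all $\mu_j$ lie in the open gaps, then $G(\mu_j)=0$, and so
\[
dS=\sum_j\eps_jg'(\mu_j)\,d\mu_j=\sum_ky_k\sum_j\eps_j\omega_k'(\mu_j)\,d\mu_j=2\sum_ky_k\,d\alpha_k.
\]
The general case follows by continuity.
\end{proof}

\section{A Sobolev estimate that is uniform in the genus}\label{sec3}
From now on $E$ is uniformly perfect. The goal of this section is the following estimate.

\begin{proposition}\label{sobolev}
For all $N$,
\[
\sum_{k=1}^N\av{y_k^2}\le C\qquad\text{and}\qquad\sum_{k=1}^N|U_k|^2\av{G(m_k)^2}\le C.
\]
\end{proposition}

For $0<\delta\le\frac14$, let $U_k^\delta$ be the set of $x\in U_k$ at distance at least $\delta|U_k|$ from both endpoints. We will use repeatedly that
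\begin{equation}\label{compare}
\delta\le\frac{|t-x|}{|t-x'|}\le\frac1\delta\qquad\text{for }x,x'\in U_k^\delta,\quad t\in\R\setminus U_k.
\end{equation}
Define
\[
B_{kj}=\frac1{\bar G'(c_j)}\int_{U_k}\frac{\bar G(x)}{x-c_j}\,dx.
\]
Uniform perfectness enters this section only through Lemma \ref{geometry}. That lemma provides a $\delta\in(0,\frac14]$, independent of $N$ and $j$, such that
\begin{equation}\label{geom}
c_j\in U_j^\delta\qquad\text{and}\qquad0<B_{jj}\le C|U_j|.
\end{equation}

\subsection{Interpolation at the critical points}
\begin{lemma}\label{upper}
We have $\sum_k\av{y_k^2}\le C\sum_j|U_j|^2\av{G(c_j)^2}$.
\end{lemma}
\begin{proof}
Lagrange interpolation of $\Pi-q$ at $c_1,\dots,c_N$ gives
\[
G(z)-\bar G(z)=\sum_jG(c_j)\frac{\bar G(z)}{\bar G'(c_j)(z-c_j)}.
\]
Integrating over $U_k$, we get $y_k=\sum_jB_{kj}G(c_j)$. By \eqref{orth},
\begin{equation}\label{pyth}
\sum_k\av{y_k^2}=\sum_j\av{G(c_j)^2}\sum_kB_{kj}^2.
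\end{equation}

For $k\ne j$, an integration by parts shows that
\[
\bar G'(c_j)B_{kj}=-\int_{U_k}\frac{g(x)}{(x-c_j)^2}\,dx<0,
\]
and $\bar G'(c_j)>0$. The function $\bar G(z)/(z-c_j)$ is analytic in the upper half-plane, is $O(z^{-2})$ at infinity, and has only inverse square root singularities on $\R$. Its integral over $\R$ therefore vanishes. It is purely imaginary on $E_N$ and negative on $\R\setminus[e_-,e_+]$. Taking real parts, we find $\sum_kB_{kj}\ge0$, that is, $\sum_{k\ne j}|B_{kj}|\le B_{jj}$. Hence $\sum_kB_{kj}^2\le2B_{jj}^2$, and the lemma follows from \eqref{geom} and \eqref{pyth}.
\end{proof}

\subsection{A sum rule}
Almost surely $\mu_k\in U_k$ for all $k$. The equation $G(\mu_k)=0$ then says that the two sides of the gap balance:
\[
\kappa_k:=\int_{t\le l_k}\frac{d\nu(t)}{\mu_k-t}=\int_{t\ge r_k}\frac{d\nu(t)}{t-\mu_k}.
\]

\begin{lemma}\label{sumrule}
Almost surely, $\sum_k(\mu_k-l_k)(r_k-\mu_k)\kappa_k^2\le1$.
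\end{lemma}
\begin{proof}
For $t\le l<\mu<r\le t'$,
\[
\frac{(\mu-l)(r-\mu)}{(\mu-t)(t'-\mu)}=\frac1{t'-t}\Big((r-\mu)\frac{\mu-l}{\mu-t}+(\mu-l)\frac{r-\mu}{t'-\mu}\Big)\le\frac{r-l}{t'-t}.
\]
Write $\kappa_k^2$ as the product of its two expressions. The sum in the lemma is then at most
\[
\iint_{t<t'}\ \sum_{k:\,U_k\subset(t,t')}\frac{|U_k|}{t'-t}\,d\nu(t)\,d\nu(t')\le1.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{sobolev}}
On $U_k$, write $G(x)=(x-\mu_k)p_k(x)$. Then
\begin{equation}\label{pk}
p_k(x)=\frac{\prod_{j\ne k}|x-\mu_j|}{|R(x)|^{1/2}}=\int\frac{d\nu(t)}{|t-x|\,|t-\mu_k|}.
\end{equation}
Put
\[
Z_k=\int_{U_k}p_k(x)\,dx,\qquad P_k=|U_k|\,p_k(c_k),
\]
and let $\av{\cdot}_k$ denote the conditional expectation given $(\mu_j)_{j\ne k}$.

The first expression in \eqref{pk} shows that $Z_k$ and $P_k$ do not depend on $\mu_k$. By \eqref{vandermonde}, it also shows that the conditional density of $\mu_k$ is $p_k/Z_k$. The second expression, together with \eqref{compare} and \eqref{geom}, gives
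\begin{equation}\label{pbounds}
\delta P_k\le|U_k|\,p_k(x)\le\delta^{-1}P_k\quad\text{for }x\in U_k^\delta,\qquad\text{and}\qquad P_k\le2\delta^{-1}\kappa_k.
\end{equation}
In particular,
\begin{equation}\label{GP}
|G(c_k)|+|G(m_k)|\le CP_k.
\end{equation}
Moreover, the conditional density of $\mu_k$ is at least $\delta P_k/(|U_k|Z_k)$ on the interval $U_k^\delta$, whose length is at least $|U_k|/2$. This has two consequences.

First, the conditional probability that $\mu_k\in U_k^\delta$ is at least $cP_k/Z_k$. On this event, \eqref{pbounds} gives $|U_k|^2P_k^2\le C(\mu_k-l_k)(r_k-\mu_k)\kappa_k^2$. Lemma \ref{sumrule} therefore yields
\begin{equation}\label{first}
\sum_k|U_k|^2\av{P_k^3/Z_k}\le C.
\end{equation}

Second, the conditional variance of $\mu_k$ is at least $c|U_k|^2P_k/Z_k$. Since
\[
y_k=\int_{U_k}(x-\mu_k)p_k(x)\,dx=Z_k\big(\av{\mu_k}_k-\mu_k\big),
\]
we obtain
\begin{equation}\label{second}
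|U_k|^2\av{P_kZ_k}\le C\av{y_k^2}.
\end{equation}

Let $X=\sum_k\av{y_k^2}$, which is finite because $S$ is smooth, and let $Y=\sum_k|U_k|^2\av{P_k^2}$. Lemma \ref{upper} and \eqref{GP} give $X\le CY$. On the other hand, $P_k^2=(P_k^3/Z_k)^{1/2}(P_kZ_k)^{1/2}$. The Cauchy--Schwarz inequality, \eqref{first} and \eqref{second} give $Y\le CX^{1/2}$. Hence $X\le C$ and $Y\le C$. The second bound of the proposition follows from \eqref{GP}.\qed

\section{Compactness}\label{sec4}
We restore the index $N$. For $z\in(e_+,\infty]$, define the following function on $\T^\infty$:
\[
S^N_z(\alpha)=\sum_{j=1}^N\eps_j\,g_N(z,\mu_j),\qquad\text{where }(\mu_j,\eps_j)_{j\le N}=D^N(\alpha).
\]
Thus $S_\infty^N=S^N$.

A bound on the gradient does not by itself give compactness on $\T^\infty$, because the Fourier mass could drift to distant coordinates. To exclude this we use an $L^1$ bound. Since $\av\nu=\rho_N$,
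\begin{equation}\label{L1}
\|y_k\|_1\le I_k^N:=\int_{U_k}\int\frac{d\rho_N(t)}{|t-x|}\,dx,\qquad\text{and}\qquad\lim_{K\to\infty}\ \sup_N\sum_{K<k\le N}(I_k^N)^2=0
\end{equation}
by Lemma \ref{tails}. We also use Weissler's theorem \cite{Weissler}: for $1<p<q<\infty$, the multiplier $r^{|n|}$ is a contraction from $L^p(\T)$ to $L^q(\T)$ if $0\le r\le\sqrt{(p-1)/(q-1)}$. This property passes to products by Minkowski's inequality. With $p=4/3$ and $q=2$, it gives
\begin{equation}\label{hyper}
\sum_{n\in\Z^N}3^{-|n|_1}|\hat f(n)|^2\le\|f\|_{4/3}^2\le\|f\|_1\|f\|_2,\qquad f\in L^2(\T^N).
\end{equation}

\begin{proposition}\label{compact}
For each $z\in(e_+,\infty]$, the sequence $(S_z^N)_{N\ge1}$ is relatively compact in $L^2(\T^\infty)$.
\end{proposition}
\begin{proof}
Suppose first that $z=\infty$. By Lemma \ref{gradient} and Proposition \ref{sobolev},
\[
\sum_n|n|_2^2\,|\widehat{S^N}(n)|^2\le C.
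\]
As $\av{S^N}=0$, the sequence is bounded in $L^2$. The frequencies with $|n|_2^2>L$ contribute at most $C/L$ to $\|S^N\|_2^2$.

Next consider the frequencies with $|n|_2^2\le L$ and $n_k\neq0$ for some $k>K$. Since $|n|_1\le|n|_2^2$, it follows from \eqref{hyper} that they contribute at most
\[
\sum_{k>K}\ \sum_{|n|_1\le L}|\widehat{y_k}(n)|^2\le3^L\sum_{k>K}\|y_k\|_1\|y_k\|_2\le C\,3^L\Big(\sum_{K<k\le N}(I_k^N)^2\Big)^{1/2}.
\]
For fixed $L$, this tends to zero as $K\to\infty$, uniformly in $N$, by \eqref{L1}. The remaining frequencies lie in a finite set that depends only on $K$ and $L$. This proves relative compactness.

For finite $z$, the M\"obius map $x\mapsto1/(z-x)$ is increasing and bi-Lipschitz on $[e_-,e_+]$, so it sends $E$ to a uniformly perfect set. It preserves harmonic measures, hence the Abel maps, and it turns $g_N(z,\cdot)$ into the Green function with pole at infinity. The first case therefore applies.
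\end{proof}

\section{Proofs of Theorems \ref{thm1}--\ref{thm3}}\label{sec5}
By Lemma \ref{tails}, $\sum_jh_j^2<\infty$. We first record some standard comparisons. Fix $k$ and $z\in(e_+,\infty]$. By Harnack's inequality in $\hat\C\setminus[e_-,e_+]$, we have $g_N(z,x)\le g(z,x)\le C_zg(x)$ for $x\in[e_-,e_+]$.

Consider the circle with diameter $[e_--1,m_k]$, on which $g$ is bounded below. By the maximum principle, $\omega_k^N\le C_kg$ inside this circle and $1-\omega_k^N\le C_kg$ outside it, for all $N\ge k$. The same holds for $\omega_k$. Hence
\begin{equation}\label{dominate}
|\tilde\omega_k^N|,\ |\tilde\omega_k|\le C_kh_j\quad\text{on }U_j\ \ (j\ne k),\qquad g_N(z,\cdot)\le g(z,\cdot)\le C_zh_j\quad\text{on }U_j.
\end{equation}
The differences $\omega_k-\omega_k^N$ and $g(z,\cdot)-g_N(z,\cdot)$ are harmonic off $E_N$, and they are $O(\max_{j>N}h_j)$ on $E_N$. They therefore tend to zero uniformly. In particular, $\capa(E_N)\to\capa(E)$ and $\Omega_k^N\to\Omega_k$.

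\subsection{Proof of Theorem \ref{thm1}}
\emph{Step 1: the measure $\PP$.} By Proposition \ref{law}, the first $K$ points of $D^N(\alpha)$ have the density $\det((\omega_k^N)'(\mu_j))_{j,k\le K}$. It converges to \eqref{density} locally uniformly on $U_1\times\dots\times U_K$. The distribution function of $\mu_j$ is $\omega_j^N$, which converges uniformly on $[l_j,r_j]$ to the continuous function $\omega_j$. So no mass escapes to the endpoints. Thus \eqref{density} defines a consistent family of probability densities, and $\PP$ exists and is unique by Kolmogorov's extension theorem. The finite-dimensional marginals of $D^N(\alpha)$ converge to those of $\PP$.

\emph{Step 2: the series.} For $z\in(e_+,\infty]$, let $S_z(D)=\sum_j\eps_jg(z,\mu_j)$. Conditionally on $(\mu_j)$, the series $S_z$ and $\cA_k$ have independent symmetric terms. By \eqref{dominate}, they converge almost surely, and their tails beyond an index $K\ge k$ have second moment $O(\sum_{j>K}h_j^2)$. The same tail bound holds for the sums defining $S_z^N$ and $\cA_k^N$, uniformly in $N$.

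For fixed $K$, the partial sums converge jointly in law, by Step 1 and the uniform convergence of their terms. Since $\cA_k^N(D^N(\alpha))=\alpha_k$ for $k\le N$, we conclude that
\begin{equation}\label{joint}
\big(\alpha,\ D^N(\alpha),\ S_z^N(\alpha)\big)\longrightarrow\big(\cA(D),\ D,\ S_z(D)\big)\qquad\text{in law},
\end{equation}
where $D$ has law $\PP$. (The coordinates $j>N$ of $D^N$ may be filled in arbitrarily.) In particular, $\cA$ carries $\PP$ to the Haar measure.

\emph{Step 3: $S_z$ is a function of the angles.} By Proposition \ref{compact}, a subsequence of $S_z^N$ converges in $L^2(\T^\infty)$ to a Borel function $s_z$. By \eqref{joint}, the pair $(\cA(D),S_z(D))$ has the same law as $(\alpha,s_z(\alpha))$. Hence
\begin{equation}\label{function}
S_z(D)=s_z(\cA(D))\qquad\PP\text{-almost surely}.
\end{equation}
This identity determines $s_z$ almost everywhere. So the whole sequence $S_z^N$ converges to $s_z$ in $L^2$.

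\emph{Step 4: the functions $S_z$ determine $D$.} Let $B$ be a closed disc in $\C\setminus E$. For all large $j$, the function $g(\cdot,\mu_j)$ is harmonic near $B$, and by Harnack's inequality it is at most $C_Bh_j$ on $B$. A series with independent random signs and square summable norms converges almost surely in a Hilbert space. So the tail of $\sum_j\eps_jg(\cdot,\mu_j)$ converges almost surely in $L^2(B)$, and hence locally uniformly in the interior of $B$.

Countably many such discs cover $\C\setminus E$. Thus, for $D$ in a Borel set $\cD_0$ of full measure, $z\mapsto S_z(D)$ is harmonic on $\C\setminus E$ except for a logarithmic singularity of sign $\eps_j$ at each $\mu_j\in U_j$. It is also symmetric under complex conjugation. After shrinking $\cD_0$, we may assume that \eqref{function} holds on $\cD_0$ for all rational $z>e_+$.

Let $D,D'\in\cD_0$ satisfy $\cA(D)=\cA(D')$. Then $S_z(D)-S_z(D')$ vanishes on $(e_+,\infty)$. By symmetry, its normal derivative vanishes there too, so it vanishes identically. The singularities of $S_z(D)$ and $S_z(D')$ therefore coincide, and $D=D'$. Thus $\cA$ is one-to-one on $\cD_0$. By the Lusin--Souslin theorem, it has a Borel inverse $\alpha\mapsto D(\alpha)$, defined almost everywhere.

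\emph{Step 5: convergence in measure.} Let $\phi$ be continuous on $\cD$ and let $\chi$ be continuous on $\T^\infty$. By \eqref{joint},
\[
\|\phi\circ D^N-\chi\|_1\longrightarrow\|\phi\circ D-\chi\|_1.
\]
We can choose $\chi$ to make the right-hand side arbitrarily small. Hence $\phi\circ D^N\to\phi\circ D$ in $L^1$ for every $\phi$, which means that $D^N\to D$ in measure.\qed

\subsection{Proof of Theorem \ref{thm2}}
By Step 3, $S^N\to S$ in $L^2(\T^\infty)$. Translations act continuously on this space, and $\Omega^N\to\Omega$ coordinatewise. So $S^N(\cdot+\Omega^N)\to S(\cdot+\Omega)$ in $L^2$ as well. By Lemma \ref{entries}, Theorem \ref{thm1} and $\sum_j|U_j|<\infty$, the functions $a^N,b^N$ converge in measure to \eqref{ab}. They are bounded by $\max|e_\pm|$, so they converge in $L^2$. Note that $a>0$ almost everywhere.

In the same way, every entry of $J^N(\alpha)$ converges in $L^2$ to the corresponding entry of $J(\alpha)$. We pass to a subsequence along which, for almost every $\alpha$, all entries and all coordinates of $D^N(\alpha)$ converge. Then $J^N(\alpha)\to J(\alpha)$ strongly. Hence the spectrum of $J(\alpha)$ lies in $\bigcap_NE_N=E$, and the measures $\nu,\tau_+,\tau_-$ of $J^N(\alpha)$ converge weakly to those of $J(\alpha)$.

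\emph{The divisor.} For $D\in\cD$, let $\xi_D$ equal $\frac12$ on $E$, $1$ on each $(l_j,\mu_j)$, and $0$ on each $(\mu_j,r_j)$. The formula for $G$ in (F1) is the finite gap case of
\begin{equation}\label{xi}
G(z)=\frac1{e_+-z}\exp\int_{e_-}^{e_+}\frac{\xi_D(t)}{t-z}\,dt.
\end{equation}
By dominated convergence, \eqref{xi} holds for $J(\alpha)$ with $D=D(\alpha)$. This identifies the points $\mu_j$. By \eqref{G}, the atom of $\tau_{\eps_j}$ at a point $\mu_j\in U_j$ has mass
\begin{equation}\label{atom}
1/G'(\mu_j)\ge\dist(\mu_j,E)^2.
\end{equation}
This bound for $J^N(\alpha)$ survives the weak limit, which identifies the signs. So the divisor of $J(\alpha)$ is $D(\alpha)$, and $\alpha=\cA(D(\alpha))$ is determined by $J(\alpha)$.

\emph{The density of states.} We follow a standard argument; see \cite{Simon}. Since $S\in L^1$, Birkhoff's theorem gives $S(\alpha+n\Omega)/n\to0$ almost everywhere. By \eqref{ab}, it follows that $(a_1\cdots a_n)^{1/n}\to\capa(E)$.

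Now apply Birkhoff's theorem to the functions $(J(\alpha)^p)_{00}$, $p\ge0$. For almost every $\alpha$, the averages of the spectral measures of $\delta_1,\dots,\delta_n$ converge to a probability measure $\rho_\alpha$ on $E$. Comparing moments shows that $\rho_\alpha$ is also the limit of the normalized eigenvalue distributions of the truncations $J_{[1,n]}$.

The corner entry of $(J_{[1,n]}-z)^{-1}$ has modulus at most $1/|\mathrm{Im}\,z|$, so
\[
|\det(J_{[1,n]}-z)|\ge|\mathrm{Im}\,z|\,a_1\cdots a_{n-1}.
\]
Hence $\int\log|z-t|\,d\rho_\alpha(t)\ge\log\capa(E)$ for $z\notin\R$. By monotone convergence this also holds for $z\in\R$. So $\rho_\alpha$ minimizes the logarithmic energy on $E$, and $\rho_\alpha=\rho$. As $E$ is regular, the support of $\rho$ is $E$. The spectrum of $J(\alpha)$ is therefore all of $E$. This proves (a) and (b).

\emph{Almost periodicity.} Choose trigonometric polynomials $T_i$ on $\T^\infty$ with $\sum_i\|a-T_i\|_2^2<\infty$. By Birkhoff's theorem, the limits
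\[
d_i(\alpha)=\lim_{n\to\infty}\frac1{2n+1}\sum_{|k|\le n}|a-T_i|^2(\alpha+k\Omega)
\]
exist almost everywhere, and $\int d_i\,d\alpha=\|a-T_i\|_2^2$. Hence $d_i(\alpha)\to0$ almost everywhere. The sequence $k\mapsto T_i(\alpha+k\Omega)$ is a finite sum of exponentials whose frequencies are integer combinations of the $\Omega_j$. The same argument applies to $b$, and (c) follows.\qed

\subsection{Proof of Theorem \ref{thm3}}
(a) By Proposition \ref{sobolev} and Fatou's lemma, for almost every $\alpha$ the function $G$ of $J(\alpha)$ satisfies
\begin{equation}\label{finite}
\sum_k|U_k|^2G(m_k)^2<\infty.
\end{equation}
Let $t_0\in E$, and let $k\to\infty$ along gaps with $\dist(t_0,U_k)\le C_{t_0}|U_k|$. Then $m_k\to t_0$, and
\[
|t_0-m_k|\le(C_{t_0}+\tfrac12)|U_k|\le(2C_{t_0}+1)|t-m_k|\qquad\text{for all }t\in E.
\]
By dominated convergence, $(t_0-m_k)G(m_k)\to\nu(\{t_0\})$. The first inequality above and \eqref{finite} force $\nu(\{t_0\})=0$. So $\nu$ has no atoms. By translation invariance, the same holds almost surely for the spectral measure of every $\delta_n$. Thus $J(\alpha)$ has no eigenvalues. Since $|E|=0$, it has no absolutely continuous spectrum either.

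(b) Suppose that $a$ and $b$ have continuous versions, and use these to define $J(\alpha)$ for every $\alpha$, allowing some $a_n$ to vanish. Then $J(\alpha)$ is norm continuous in $\alpha$, so its spectrum is $E$ for every $\alpha$. Each $J(\alpha)$ is a norm limit of its own translates by arbitrarily large amounts. Translating finitely supported approximate eigenvectors far to the right, we obtain
\begin{equation}\label{halfline}
E\subset\sigma(J_+(\alpha))\qquad\text{for every }\alpha.
\end{equation}

Define $D^*\in\cD$ as follows. For the infinitely many gaps to the left of $U_1$, put $(\mu_j,\eps_j)=(m_j,+1)$. For all other gaps, put $\mu_j=r_j$. The densities \eqref{density} are real analytic and not identically zero, so $\PP$ has full support. We can therefore find points $\alpha^{(i)}$, at which \eqref{xi} and Theorem \ref{thm2}(a) hold, such that $D(\alpha^{(i)})\to D^*$. By compactness we may assume that $\alpha^{(i)}\to\alpha$.

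By \eqref{atom} and weak convergence, the measure $\tau_+$ of $J(\alpha)$ has infinitely many atoms. Hence $a_n>0$ for all $n\ge0$, the vector $\delta_1$ is cyclic for $J_+(\alpha)$, and $\sigma(J_+(\alpha))$ is the support of $\tau_+$.

On the other hand, \eqref{xi} holds for $J(\alpha)$ with $D=D^*$. Since $|E|=0$, we have $\xi_{D^*}=1$ almost everywhere on $(l_1,e_+)$. Thus
\[
G(z)=\frac1{l_1-z}\exp\int_{e_-}^{l_1}\frac{\xi_{D^*}(t)}{t-z}\,dt
\]
is analytic, real and nonzero on $(l_1,\infty)$. By \eqref{G}, the measure $\tau_+$ has no mass there. So $e_+\notin\sigma(J_+(\alpha))$, which contradicts \eqref{halfline}.\qed

\appendix
\section{Estimates for uniformly perfect sets}\label{app}
By Pommerenke's theorem \cite{Pommerenke}, a uniformly perfect set satisfies $\capa(E\cap\{|z-e|\le s\})\ge cs$ for $e\in E$ and $0<s\le\diam E$. Hence the harmonic measure of $E\cap\{|z-e|\le s/4\}$ in the disc $|z-e|<s$ is bounded below on the circle $|z-e|=s/2$. Iterating this bound shows that $E$ is regular. It also gives a $\gamma\in(0,1)$ such that
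\begin{equation}\label{decay}
\max_{|z-e|\le s'}u\le C\Big(\frac{s'}s\Big)^\gamma\max_{|z-e|\le s}u,\qquad e\in E,\quad0<s'\le s\le\diam E,
\end{equation}
for every continuous subharmonic function $u\ge0$ on $\C$ that vanishes on $E$. This applies to $g$ and to every $g_N$.

\begin{lemma}\label{geometry}
There is a $\delta\in(0,\frac14]$ such that \eqref{geom} holds for all $j\le N$.
\end{lemma}
\begin{proof}
Write $U=U_j$ and $h=g_N(c_j)=\max_Ug_N$. By Harnack's inequality in $\C\setminus(\R\setminus U)$, we have $g_N(x+i|U|)\le Ch$ for $|x-m_j|\le2|U|$. Since $g_N(x+iy)$ increases with $|y|$, it follows that $g_N\le Ch$ on the discs of radius $|U|$ about $l_j$ and $r_j$. By \eqref{decay}, there is a $\delta\in(0,\frac14]$, depending only on $E$, such that $g_N\le h/2$ within distance $\delta|U|$ of these endpoints. In particular, $c_j\in U^\delta$.

Put $\Gamma=\bar G'(c_j)=|g_N''(c_j)|$. By \eqref{compare} with $\delta/2$ in place of $\delta$,
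\[
|g_N''(x)|=\int\frac{d\rho_N(t)}{(t-x)^2}\le C\Gamma\qquad\text{for }x\in U^{\delta/2}.
\]
Taylor's formula between $c_j$ and an endpoint of $U^\delta$ then gives $h\le C\Gamma|U|^2$. Now
\[
\Gamma B_{jj}=\int_U\frac{|g_N'(x)|}{|x-c_j|}\,dx.
\]
On $U^{\delta/2}$ the integrand is at most $C\Gamma$. On the rest of $U$ we have $|x-c_j|\ge\delta|U|/2$, while $\int_U|g_N'|\,dx=2h$. Hence $\Gamma B_{jj}\le C\Gamma|U|+Ch/|U|\le C\Gamma|U|$.
\end{proof}

\begin{lemma}\label{tails}
The limit in \eqref{L1} holds, and $\sum_jh_j^2<\infty$.
\end{lemma}
\begin{proof}
After rescaling, we may assume that $\diam E=1$. By \eqref{decay}, $g_N(z)\le g(z)\le C|z-e|^\gamma$ for $e\in E$ and $|z-e|\le2$. Jensen's formula gives $\rho_N([e-s,e+s])\le Cs^\gamma$. For $k\le N$, the function $d_k(t)=\dist(t,U_k)$ therefore satisfies $\rho_N(d_k\le s)\le Cs^\gamma$, and
\begin{equation}\label{single}
I_k^N=\int\log\Big(1+\frac{|U_k|}{d_k(t)}\Big)d\rho_N(t)\le C\int_0^\infty\frac{|U_k|\,s^{\gamma-1}}{s+|U_k|}\,ds\le C|U_k|^\gamma.
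\end{equation}

For $n\ge1$, let $\Lambda_n$ be the set of $k\le N$ with $2^{-n}<|U_k|\le2^{1-n}$. It has at most $2^n$ elements. Put $s=2^{-n/\gamma}$, and split the integral that defines $I_k^N$ according to whether $|t-x|>s$. The parts with $|t-x|>s$ add up to at most $2\log(1/s)$, because the gaps are disjoint. Each part with $|t-x|\le s$ is at most
\[
\int\log_+\frac s{d_k(t)}\,d\rho_N(t)\le Cs^\gamma=C2^{-n}.
\]
Hence $\sum_{k\in\Lambda_n}I_k^N\le Cn$. Together with \eqref{single}, this gives
\[
\sum_{k\in\Lambda_n}(I_k^N)^2\le Cn2^{-n\gamma}.
\]
The right-hand side is summable and independent of $N$, and $|U_k|\to0$. This proves the limit in \eqref{L1}, and it shows that $\sum_{k\le N}(I_k^N)^2\le C$. Finally, $2\max_{U_k}g_N=\int_{U_k}|g_N'|\,dx\le I_k^N$, and $g_N$ increases to $g$. Hence $\sum_kh_k^2<\infty$.
\end{proof}

\end{document}
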